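# Canted order and the critical frontier near saturation in the three-dimensional spin-1/2 Heisenberg antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the isotropic spin-1/2 Heisenberg antiferromagnet in a uniform field on the simple cubic and body-centered cubic lattices, with no cluster or decoupling approximation. We prove that just below the saturation field $H_s=2zJ$ there is long-range order perpendicular to the field, at all temperatures up to a constant times $(H_s-H)^{2/3}$. We also prove absence of order above a curve of the same form, whose amplitude is explicit and equals the value predicted by dilute-magnon theory. The critical field therefore satisfies $H_s-H_c(T)\asymp T^{3/2}$, and the frontier meets the field axis at a right angle.

## I. Introduction

A strong field polarizes a Heisenberg antiferromagnet completely. Slightly below saturation the reversed spins form a dilute gas of bosons [1], and their condensation corresponds to a staggered moment perpendicular to the field. Falk's variational treatment [2] and the Bose-gas theory of Batyev and Braginskii [3] predict that the critical field decreases as $T^{3/2}$. Experimentally, this power law is the usual signature of magnon condensation [4].

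Neto *et al.* [5] computed the frontier of the spin-1/2 model on the simple cubic (sc) and body-centered cubic (bcc) lattices by effective-field renormalization. Their order parameter is the staggered moment *along* the field. Their curves are reentrant, and they conjectured that the exact frontier has no such reentrance and reaches the field axis perpendicularly.

On the rigorous side, reflection positivity gives Néel order in zero field [6], but it does not apply in a uniform field. The recent work [7] treats nonuniform couplings, also in zero field. For the continuum Bose gas there are upper bounds on the critical temperature at fixed density [8]. Two recent preprints [9] prove condensation of dilute hard spheres, in the ground state and at temperatures far below the expected transition. We know of no earlier proof of an ordered phase near saturation in the present model, or of the $T^{3/2}$ law.

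Our aim is to prove both. We obtain order by shifting particles along random routes and taking a second moment. This strategy comes from [9], which builds on [10]. To reach the correct temperature scale we add three ingredients: pointwise density bounds in weak potentials, a family of exactly independent particle moves, and routes that need estimates only on sparse sets of cells.

Section II develops the formalism. Section III states and proves the two theorems, and Section IV gives the conclusions.

## II. Model and Formalism

In terms of Pauli matrices the Hamiltonian is

$$\mathcal H=J\sum_{\langle xy\rangle}\vec\sigma_x\cdot\vec\sigma_y-H\sum_x\sigma^3_x,\qquad J>0. \tag{1}$$

Both lattices are identified with $\mathbb Z^3$ through a primitive basis. The set $\mathcal S$ of nearest-neighbor vectors is $\{\pm e_1,\pm e_2,\pm e_3\}$ for sc ($z=6$), with $\pm(1,1,1)$ added for bcc ($z=8$). We work on the torus $\Lambda=(\mathbb Z/L\mathbb Z)^3$ with $L$ even. Distances are in the maximum norm, and $D(x,r)$ is the closed ball. With $\epsilon_x=(-1)^{x_1+x_2+x_3}$, the order parameters are

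$$m_\perp^2=L^{-6}\Big\langle\Big(\sum_x\epsilon_x\sigma_x^1\Big)^2\Big\rangle,\qquad m_\parallel^2=L^{-6}\Big\langle\Big(\sum_x\epsilon_x\sigma_x^3\Big)^2\Big\rangle .$$

The letters $c,C$ denote positive constants that depend only on the lattice, unless a subscript indicates otherwise.

### A. Magnons and their paths

Put $a_x=\epsilon_x(\sigma^1_x+i\sigma^2_x)/2$ and $n_x=a_x^\dagger a_x$, and write $a(f)=\sum_xf_xa_x$. Define

$$H_s=2zJ,\qquad \mu=(H_s-H)/J,\qquad \beta=2J/k_BT .$$

Up to a constant, $\mathcal H/k_BT=\beta\mathsf H$, where

$$\mathsf H=\mathsf H_0+2\sum_{\langle xy\rangle}n_xn_y-\mu\sum_xn_x,\qquad \mathsf H_0=\sum_{\langle xy\rangle}(a_x-a_y)^\dagger(a_x-a_y).$$

We also use $\mathsf H_V=\mathsf H+\sum_xV_xn_x$, with partition function $Z_V$ and densities $\rho_x=\langle n_x\rangle$. We write $Z=Z_0$.

Let $\Delta$ generate the walk that jumps to each neighbor at rate one, and let $p_\tau=e^{\tau\Delta}$. Let $\nu$ be its path measure, with counting measure on the starting point. By the Feynman–Kac formula [11], matrix elements of $e^{-\tau\mathsf H_V}$ are integrals over one path per magnon. Each path has weight $e^{\int(\mu-V)}d\nu$, and each pair of paths has a factor $w\in[0,1]$. This factor is zero if the two paths meet. Otherwise it equals $\exp(-2\times\text{time spent as neighbors})$. Two paths are *in contact* if at some time their distance is at most one. Without contact, $w=1$.

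For $1\le\tau\le L^2$ we use the standard bounds $p_\tau(x,y)\le C\tau^{-3/2}e^{-2|x-y|/\sqrt\tau}$, and $p_\tau(x,y)\ge c_\varrho\tau^{-3/2}$ when $|x-y|\le\varrho\sqrt\tau$. Call $V$ *weak* if

$$\sup_x\sum_y\frac{|V_y|}{1+|x-y|}\le\kappa .$$

The constant $\kappa$ is chosen so small that the walk satisfies $\mathbb E_x\int_0^{L^2}|V|\le1/16$. Khasminskii's lemma then gives $\mathbb E_x\exp(8\int_0^{L^2}|V|)\le2$.

For weak $V$, $\mu>0$ and $1\le\tau\le10/\mu\le L^2$, the kernel $P_\tau=e^{\tau(\Delta-V+\mu)}$ obeys

$$P_\tau(x,y)\le C\tau^{-3/2}e^{-|x-y|/\sqrt\tau},\qquad P_\tau(x,y)\ge c_\varrho\tau^{-3/2}\ \text{ if }|x-y|\le\varrho\sqrt\tau. \tag{2}$$

Indeed, on either half of the time interval the unnormalized bridge measure is at most $C\tau^{-3/2}$ times the law of a free walk. The Cauchy–Schwarz inequality then gives the upper bound, and Jensen's inequality gives the lower bound.

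Fix a site $y$. For $0<s\le\beta$ set

$$[O]_s=Z_V^{-1}\operatorname{Tr}\big(e^{-(\beta-s)\mathsf H_V}O\,e^{-s\mathsf H_V}a_y^\dagger\big),\qquad G(x,y;s)=[a_x]_s .$$

The matrix $G(s)$ is symmetric with positive entries, and $G(x,y;\beta)=\langle a_y^\dagger a_x\rangle$. Computing the commutator of $\mathsf H_V$ with $a_x$ gives

$$\partial_sG=(\Delta-V+\mu)G-I,\qquad I(x,y;s)=2\sum_{x'\sim x}[n_xa_{x'}+n_{x'}a_x]_s\ge0. \tag{3}$$

We extend $G$ periodically in $s$. Just after each multiple of $\beta$ it jumps by $\operatorname{diag}(1-2\rho_x)$.

### B. Two correlation inequalities

The next lemma is of Lee–Yang type, in the tradition of Asano and of Suzuki and Fisher [12]. An analogue of part (b) for Hubbard susceptibilities appears in [7].

**Lemma 1.** *The following hold for all $\beta,\mu,V$.*

*(a) Insert two creation operators $1,2$ and two annihilation operators $3,4$ at arbitrary sites and times in the normalized trace. Call the result $G_4$, and let $G_{ij}$ be the value with only $i,j$ inserted. Then $G_4\le2(G_{13}G_{24}+G_{14}G_{23})$.*

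*(b) $|\langle\sigma^3_x\sigma^3_y\rangle-\langle\sigma^3_x\rangle\langle\sigma^3_y\rangle|\le\epsilon_x\epsilon_y\langle\sigma^1_x\sigma^1_y\rangle$.*

*Proof.* A polynomial is *stable* if it is identically zero, or has no zero with all variables in the open upper half-plane. Products and limits preserve stability.

A quadratic form with nonnegative coefficients is stable exactly when its matrix has at most one positive eigenvalue [13]. For such a form $\sum_{i<j\le4}c_{ij}\alpha_i\alpha_j$ the determinant is therefore nonpositive. By Heron's formula, this means that

$$\sqrt{c_{12}c_{34}},\quad\sqrt{c_{13}c_{24}},\quad\sqrt{c_{14}c_{23}}\quad\text{satisfy the triangle inequalities.} \tag{4}$$

To an operator $O$ assign the symbol $\sum_{X,Y\subset\Lambda}\langle X|O|Y\rangle\,\xi^X\eta^{\Lambda\setminus Y}$. Operator products and partial traces are obtained from products of symbols by contractions

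$$f_0+f_1\xi+f_2\eta+f_3\xi\eta\ \longmapsto\ f_1+f_2 .$$

A contraction preserves stability: set $\xi=\eta$, differentiate, and let $\xi\to0$, using the Gauss–Lucas and Hurwitz theorems.

By Trotter's formula, $e^{-s\mathsf H_V}$ is a limit of products of one-site factors $e^{\lambda n_x}$ with $\lambda$ real and bond factors

$$1+\tau(a_x^\dagger a_y+a_y^\dagger a_x+n_x+n_y-2n_xn_y),\qquad\tau>0 .$$

The one-site factor has the stable symbol $e^\lambda\xi+\eta$. The bond factor has symbol $(\xi_x+\eta_x)(\xi_y+\eta_y)+\tau(\xi_x+\xi_y)(\eta_x+\eta_y)$. Its Hessian has eigenvalues $2+2\tau,0,-2\tau,-2$, so it is stable too.

For (a), insert $\alpha_i+a^\dagger$ for $i=1,2$ and $1+\alpha_ja$ for $j=3,4$. Their symbols $\alpha\xi+\alpha\eta+\xi\eta$ and $\xi+\eta+\alpha$ are stable. By number conservation the normalized trace is a quadratic form in the $\alpha$'s, and (4) gives $\sqrt{G_4}\le\sqrt{G_{13}G_{24}}+\sqrt{G_{14}G_{23}}$.

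For (b), the case $x=y$ is trivial. Otherwise let $\pi_{ij}$ be the joint law of $(n_x,n_y)$. Applying (4) to the two-site density matrix gives

$$|\sqrt{\pi_{11}\pi_{00}}-\sqrt{\pi_{10}\pi_{01}}|\le\langle a_x^\dagger a_y\rangle .$$

The two square roots add up to at most $1/2$. The left side of (b) is $4|\pi_{11}\pi_{00}-\pi_{10}\pi_{01}|$, and the right side is $2\langle a_x^\dagger a_y\rangle$. ∎

If the densities at $x$ and its neighbors are at most $\hat\rho$, part (a) gives

$$I(x,y;s)\le8\hat\rho\,\big((2z+\Delta)G\big)(x,y;s). \tag{5}$$

### C. Magnon density in a weak potential

**Lemma 2.** *If $\mu>0$ is small, $\mu\beta^{3/2}$ is large and $L\ge L_0(\mu)$, then $c\mu\le\rho_x\le C\mu$ for every weak $V$ and every $x$.*

*Proof of the upper bound.* The idea is that where $G$ is too large, the hard core removes weight faster than $\mu$ adds it.

Let $\theta$ be a small constant, fixed below. Choose $t_0=r^2=\beta/n$, with $n\ge2$ an integer and $\theta/3\le\mu r^3\le\theta$. Put

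$$\bar G=r^{-3}+\max_{x,y,\ 1\le j\le n}G(x,y;jt_0).$$

Fix $x,y$ and $s=jt_0$ with $0\le j<n$, reading $s=0$ as $0^+$. Write $D=D(x,r)$, and let

$$\mathcal E=\big(P_{t_0}G(s)-G(s+t_0)\big)(x,y)\ge0$$

be the weight lost in one step. For diagonal $F$ and $0\le u\le t_0$, the path formula gives

$$[Fa_q]_{s+u}=\sum_p\int\mathcal M_p(d\omega)\,F(\omega_u)\,P_u^\omega(p,q).$$

Here $p$ is the position at time $s$ of the magnon removed at $q$, and $\omega$ is the history of the other magnons during $[s,s+t_0]$. The positive measure $\mathcal M_p$ has mass $G(p,y;s)$ and does not depend on $u$. The kernel $P_u^\omega\le P_u$ includes the factors $w$ between the removed magnon and $\omega$.

Let $U(\omega)$ be the set of $u\in[t_0/3,2t_0/3]$ at which $\omega_u$ meets $D$. For such $u$, let $\xi_u$ be the first occupied site of $D$ in a fixed order. For $p\in D$, let $h$ be the weight of free paths from $p$, stopped at the first $u\in U$ at which they are at $\xi_u$. The strong Markov property and (2) give

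$$cr^{-3}|U|\le\int_UP_u(p,\xi_u)\,du\le h\int_0^{t_0}\max P_u\,du\le Ch .$$

These paths are killed by the hard core, and each continues to $x$ with free weight at least $cr^{-3}$. Hence $(P_{t_0}-P_{t_0}^\omega)(p,x)\ge cr^{-6}|U|$, and

$$\mathcal E\ge cr^{-6}\int_{t_0/3}^{2t_0/3}du\sum_{p\in D}\big\{G(p,y;s)-\mathcal M_p(\omega_u\cap D=\emptyset)\big\}. \tag{6}$$

Let $\Pi$ project onto configurations with $D$ empty. For $p\in D$ we have $\sum_{q\in D}P_u(p,q)\ge c$. Splitting $P_u=P_u^\omega+(P_u-P_u^\omega)$, we obtain

$$\sum_{p\in D}\mathcal M_p(\omega_u\cap D=\emptyset)\le C[\Pi a(1_D)]_{s+u}+C\sum_{q\in D}\big(P_uG(s)-G(s+u)\big)(q,y).$$

The last sum is at most $Cr^3\mathcal E$, by (2) and $G(s+t_0)\le P_{t_0-u}G(s+u)$. Also $\|\Pi a(1_D)\|=|D|^{1/2}$. The Cauchy–Schwarz inequality for the trace therefore bounds the first term by $Cr^{3/2}G(y,y;s+u)^{1/2}\le Cr^{3/2}\bar G^{1/2}$.

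Insert these bounds in (6) and use $P_{t_0}\le Cr^{-3}$. Entry by entry,

$$G(s+t_0)\le QG(s)+Cr^{-5/2}\bar G^{1/2},\qquad Q(x,p)=P_{t_0}(x,p)\Big(1-\frac cr1_{|x-p|\le r}\Big).$$

The increments of the free walk are independent. By Cauchy–Schwarz and Khasminskii's bound, the row sums of $Q^k$ are thus at most $Ce^{-ck/r}$ for $kt_0\le1/\mu$.

Now iterate $\lfloor1/\mu t_0\rfloor$ times around the time circle. Each jump of $G$ adds at most the identity matrix, so

$$\bar G\le Ce^{-c/\theta}\bar G+C\sum_{k\ge1}(kt_0)^{-3/2}+Cr^{-3/2}\bar G^{1/2}.$$

The constants do not depend on $\theta$. Fixing $\theta$ small gives $\bar G\le Cr^{-3}\le C\mu$. It follows that $G(x,y;s)\le C\mu$ for $\beta/2\le s\le\beta$, and in particular $\rho_x\le C\mu$.

*Proof of the lower bound.* Put $c_0=1/32z$ and $\varrho=R_0\mu^{-1/2}$. We first show that for a large constant $R_0$, every ball $D(x,\varrho+1)$ contains a site $x'$ with $\rho_{x'}>c_0\mu$.

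Suppose not. By (3) and (5), the positive function $g=\int_0^\beta G(\cdot,y;s)\,ds$ satisfies $\mathcal Lg\ge0$ on $D(x,\varrho)$, where

$$\mathcal L=-\Delta+V-\mu+8c_0\mu(2z+\Delta).$$

This matrix is symmetric, with nonpositive off-diagonal entries. Hence $(\psi,\mathcal L\psi)\ge\sum\psi^2\mathcal Lg/g\ge0$ for every $\psi$ supported in the ball. Weakness gives $\sum_{D(x,\varrho)}|V|\le C\varrho$. A tent function of height one then has $(\psi,\mathcal L\psi)\le C\varrho-c\mu\varrho^3$, which is negative for large $R_0$. This is a contradiction.

We now transfer the bound from $x'$ to $x$. Choose $\tau\in[1/\mu,5/\mu]$ such that $-2\tau$ lies in $[\beta/2,\beta]$ modulo $\beta$. One may take $\tau=1/\mu$ if $\beta\ge4/\mu$, and a multiple of $\beta$ otherwise. The entries of $G_*=G(-2\tau)$ are at most $C\mu$.

With $\hat\rho=C\mu$, let $\tilde P_\tau=\exp\tau\{(1-8\hat\rho)\Delta-V-16z\hat\rho\}$. This kernel also satisfies the lower bound in (2). Applying (3) and (5) in each of the two site variables gives

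$$\tilde P_\tau G_*\tilde P_\tau\le G(\beta)\le P_\tau G_*P_\tau+\sum_{1\le k\le2\tau/\beta}P_{k\beta}.$$

Let $S=\mu^3\sum G_*(p,q)$, summed over $p,q\in D(x,R_1\mu^{-1/2})$. Then $\rho_x\ge c_{R_1}S$, while

$$c_0\mu\le\rho_{x'}\le CS+C\mu e^{-c(R_1-R_0)}+C\beta^{-3/2}.$$

Taking $R_1$ and $\mu\beta^{3/2}$ large gives $S\ge c\mu$. ∎

### D. Sparse families of cells

In the rest of Section II, $R$ is a large integer and

$$K=e^{R^{3/2}},\qquad \ell=\lceil(K/\mu)^{1/3}\rceil,\qquad t=\ell^2,\qquad\beta\ge4t .$$

We choose $R$ first, then $\mu$ small, then $L$ large. Thus $K\le\mu\ell^3\le2K$, and Lemma 2 applies. Probabilities refer to the path measure of the Gibbs state with $V=0$.

Let $b=24000$, and let $n$ be the largest integer with $\ell b^n\le L/2$. The *cells* are $C_v=\ell v+[0,\ell)^3$ for $v\in\mathcal Q=\{0,\dots,b^n-1\}^3$. Let $N_v$ be the number of magnons in $C_v$ at time zero.

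Call $B\subset\mathcal Q$ *sparse* if every ball of radius $k\ge1$ contains at most $30\sqrt k$ of its points. Put $\varphi_v(x)=e^{-|x-\ell v|/\ell}$ and $\Phi=\sum_{v\in B}\varphi_v$. For sparse $B$, summation over dyadic shells gives

$$\Phi\le C,\qquad\sum_x\Phi(x)\le C\ell^3|B|,\qquad\sum_y\frac{\Phi(y)}{1+|x-y|}\le C\ell^2 .$$

So a potential bounded in absolute value by a small multiple of $\Phi/\ell^2$ is weak.

**Lemma 3.** *There are constants $s_0,c_1>0$ such that, for sparse $B$ and $0\le s\le s_0$,*

$$\big\langle e^{s\sum_x\Phi(x)n_x}\big\rangle\le e^{CsK|B|},\qquad \mathbb P(N_v\le c_1K\text{ for all }v\in B)\le e^{-cK|B|}. \tag{7}$$

*Proof.* For real $\lambda_x$, let $F=e^{\sum\lambda_xn_x}$ and

$$V_x=-\lambda_x/t-\sum_{x'\sim x}\{\cosh(\lambda_x-\lambda_{x'})-1\}.$$

Hölder's inequality for Schatten norms gives $\langle F\rangle\le Z^{-t/\beta}\|Fe^{-t\mathsf H}\|_{\beta/t}$. Write $Fe^{-t\mathsf H}$ as the product of the $k$ factors

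$$F^{j/k}e^{-t\mathsf H/k}F^{-(j-1)/k}=1-\frac tk\Big(F^{j/k}\mathsf HF^{-j/k}-\sum_x\frac{\lambda_xn_x}t\Big)+O(k^{-2}).$$

Since $a_x^\dagger a_y+a_y^\dagger a_x\le n_x+n_y$, the Hermitian part of the bracket is at least $\mathsf H_V$. Apply Hölder's inequality with exponent $k\beta/t$ to each factor, and let $k\to\infty$. This gives $\langle F\rangle\le(Z_V/Z)^{t/\beta}$.

If $V$ is weak, we integrate Lemma 2 along the segment from $0$ to $V$. With $V^\pm$ the positive and negative parts of $V$, we get

$$\log\langle F\rangle\le t\mu\sum_x(CV_x^--cV_x^+).$$

For $\lambda=s\Phi$ we have $|V|\le Cs\Phi/\ell^2$, which proves the first bound.

For the second, take $\lambda=-s_0\psi^2$, where $\psi$ is a tent of height one in each cell of $B$. Then $V$ is weak and vanishes away from these cells and their neighboring sites. Moreover $V\ge s_0\psi^2/2t-C\ell^{-4}$. Hence $\langle F\rangle\le e^{-cK|B|}$, and Markov's inequality finishes the proof. ∎

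Let $\gamma_j$ be the magnon paths restricted to $[-t,t]$. Near a sparse set, they are dominated by independent paths of density $C\mu$ in the following sense.

**Lemma 4.** *Let $B$ be sparse. For $v\in B$, let $h_v\ge0$ be a function of $m_v\in\{1,\dots,4\}$ paths that vanishes unless all their endpoints lie in $D(\ell v,r_v\ell)$. Then*

$$\mathbb E\sum\prod_{v\in B}h_v\le\prod_{v\in B}(C\mu e^{2r_v})^{m_v}\int h_v\,d\nu^{\otimes m_v},$$

*where the sum is over all assignments of distinct magnons to the arguments.*

*Proof.* Follow the chosen magnons on $[-2t,2t]$ and drop every factor $w$ that involves them there. Their chemical potential contributes $e^{4\mu t}\le2$ each. Integrate their outer portions using $p_t(u,p)\le C\ell^{-3}e^{r_v}\varphi_v(p)$. What remains is

$$Z^{-1}\operatorname{Tr}\big(e^{-(\beta-4t)\mathsf H}O^\dagger e^{-4t\mathsf H}O\big),\qquad O=\prod_va(\ell^{-3}\varphi_v)^{m_v}.$$

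All matrix elements are nonnegative. Entry by entry, $O\le24^{|B|}\mu^{\sum m_v/2}\,\mathsf E$, where $\mathsf E=e^{a(f)}$ and $f=\ell^{-3}\mu^{-1/2}\Phi$.

The trace with $\mathsf E$ in place of $O$ is convex in the time separation. It is therefore at most the larger of $\langle\mathsf E^\dagger\mathsf E\rangle$ and $\langle\mathsf E\mathsf E^\dagger\rangle$. Since $a+a^\dagger\le\mu^{1/2}+\mu^{-1/2}n$ on each site, both are at most

$$e^{\sum_x(f_x\mu^{1/2}+f_x^2)}\big\langle e^{\sum_x\Phi(x)n_x/K}\big\rangle\le e^{C|B|},$$

by (7). ∎

### E. Carriers and good cells

Fix an integer $M$. Label the magnons by their positions $u_j$ at time $-t$, and let $u_j'$ be their positions at time $t$. Condition on these endpoints and on the history outside $(-t,t)$. The paths $\gamma_j$ are then independent free bridges $\mathbb B_j$, reweighted by $\mathcal W=\prod_{i<j}w(\gamma_i,\gamma_j)$.

We shall sample the free bridges with the help of auxiliary variables, and then reweight the whole experiment by $\mathcal W$. The true paths keep their correct law. Given the true paths, the auxiliary variables have the same law as before reweighting.

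An *edge* is a pair $e=\{v,v'\}$ of cells that share a face. Magnon $j$ is *eligible* for $e$ if both its endpoints are within $2R\ell$ of $\ell v$ and of $\ell v'$.

For such $j$ and $x\in C_v\cup C_{v'}$, let $\mathbb B_{j,x}$ be the bridge through $x$ at time zero, conditioned to stay in $D(x,3R\ell)$. By the invariance principle, this last condition has probability at least $1/2$. Let $q_j$ be the time-zero marginal of $\mathbb B_j$, and let $q_{j,e}$ be its minimum on $C_v\cup C_{v'}$. A cell belongs to at most six edges, so

$$\mathbb B_j=\sum_{e\ \text{eligible}}\frac{q_{j,e}}{12}\sum_{x\in C_v\cup C_{v'}}\mathbb B_{j,x}+\text{a nonnegative remainder}. \tag{8}$$

The sampling has three steps.

1. Each magnon independently selects a term of (8), with probability equal to its mass. This is its *type*. If at least $M$ magnons have type $e$, the first $M$ of them are the *carriers* of $e$. Every non-carrier draws its path from the selected term.
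2. Suppose the edges at $v$ have $d_v$ carriers in all. Draw $d_v$ independent uniform sites of $C_v$, called *ports*. Ports are distinguished by their index. For each of these carriers $j$ and each port $x$, draw a *proposal* from $\mathbb B_{j,x}$.
3. In each cell, draw a uniform bijection from its carriers to its ports. Each carrier picks one of the two cells of its edge by a fair coin. Its true path is its proposal through the port assigned to it in that cell.

By (8), the true paths are independent with laws $\mathbb B_j$ before reweighting.

Call a cell $v$ *good* if the following hold, and *bad* otherwise:

- Every edge at $v$ has carriers.
- No proposal at $v$ is in contact with the path of a non-carrier.
- No proposal at $v$ is in contact with a proposal, at any cell, that has both a different carrier and a different port.

Goodness does not depend on step 3. Let $\mathcal G$ record everything except the bijections in good cells and the coins of edges that join two good cells. A true path through a port of a good cell has no contacts. So $\mathcal W$ is $\mathcal G$-measurable, and

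$$\text{given }\mathcal G,\text{ the unrecorded coins and bijections are independent and uniform.} \tag{9}$$

**Lemma 5.** *Given $\varepsilon>0$ and $M$, one can choose $R$ large, and then $\mu$ small, so that $\mathbb P(\text{all cells of }B\text{ are bad})\le\varepsilon^{|B|}$ for every sparse $B$.*

*Proof.* Call a path *fast* if its range has diameter greater than $R\ell$. A bad cell $v$ has at least one of four defects:

1. A fast true path enters $D(\ell v,4R\ell)$.
2. $N_v\le c_1K$.
3. Neither of these occurs, but some edge at $v$ has no carriers.
4. A forbidden contact occurs with a proposal, or with a non-carrier that is not fast.

One defect is shared by at least a quarter of $B$, and subsets of sparse sets are sparse. It therefore suffices to prove the bound for each defect separately, with arbitrarily small $\varepsilon$. Defect 2 is covered by (7).

*Defect 1.* Say a fast path has class $k\ge R$ if its diameter lies in $(k\ell,(k+1)\ell]$. If such a path spoils $v$, it stays in $D(\ell v,6k\ell)$. By sparseness it spoils at most $100k$ cells of $B$.

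The exponential martingale inequality bounds the $\nu$-measure of these paths by $Ck^3\ell^3e^{-cRk}$. Their factor in Lemma 4 is thus at most $\pi_k=CKk^3e^{12k-cRk}$.

In a minimal family of fast paths that spoils all of $B$, each path spoils a cell that no other member spoils, and $\sum100k\ge|B|$. Attach each path to such a cell. Lemma 4 bounds the probability by

$$\varepsilon^{|B|}\Big(1+\sum_{k\ge R}\pi_k\varepsilon^{-100k}\Big)^{|B|}.$$

This is at most $(2\varepsilon)^{|B|}$ for large $R$, because $K=e^{R^{3/2}}$.

*Defect 3.* Given the true paths, the types are independent. A path that is not fast and passes through $x\in C_v$ at time zero is eligible for each edge $e$ at $v$. It has type $e$ with conditional probability at least $q_{j,e}/12q_j(x)$. By the local central limit theorem, this is at least $e^{-CR}$.

There are at least $c_1K$ such paths, and $Ke^{-CR}\to\infty$. So for large $R$ they supply $M$ magnons of each required type, except with probability $\varepsilon$. Different cells involve different paths, and the probabilities multiply.

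*Defect 4.* Choose $B'\subset B$ with mutual distances greater than $20R$ and $|B'|\ge c_R|B|$. Given the true paths and types, the auxiliary variables of different cells are independent. The defect at $v$ involves only cells within $7R$ of $v$, and only magnons whose positions at times $-t,0,t$ lie in $D(\ell v,10R\ell)$. Hence the defects at the points of $B'$ are conditionally independent and involve disjoint sets of magnons.

A forbidden contact involves two paths belonging to different magnons. Each is either a true path or a freshly drawn proposal, whose law is at most twice that of the unconditioned bridge through its port. Each port is either the midpoint of a true path or a fresh uniform site. So the conditional probability of the defect at $v$ is at most a sum of $C_{R,M}$ expressions $\sum h(\gamma_{j_1},\dots,\gamma_{j_m})$, with $2\le m\le4$. Here $h$ is the contact probability for one such pattern, restricted to the ball above.

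In every pattern, the six positions of the two paths at times $-t,0,t$ are six distinct variables. This is because the two magnons differ and no port is shared. Under $(\ell^{-3}\nu)^{\otimes m}$ and the fresh sites, their joint mass function is at most $C_R\ell^{-18}$. Given these positions, the paths consist of independent bridges. Their joint law is therefore at most $C_R(\ell^{-3}\nu)^{\otimes2}$.

Given the increments of two free paths, at most $27(1+\text{number of jumps})$ relative starting points produce a contact. The mean of this number is at most $C\ell^2$. Thus $\int h\,d\nu^{\otimes m}\le C_R\ell^{3m-1}$.

Lemma 4 now bounds the probability by $(C_{R,M}/\ell)^{|B'|}$. This is at most $\varepsilon^{|B|}$ when $\mu$ is small. ∎

### F. Routes through good cells

Partition $\mathcal Q$ into nested *$j$-boxes* of side $b^j$, the $0$-boxes being the cells. Call a $j$-box bad if it contains at least two bad $(j-1)$-boxes. The following count is of a kind used for random interlacements [14].

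A bad $j$-box contains a set of $2^j$ bad cells with at most $2^i$ in any $i$-box, obtained by choosing two bad sub-boxes recursively. There are at most $b^{6\cdot2^j}$ such sets. Each is sparse, since a ball of radius $k$ meets at most eight $i$-boxes once $4^i\ge3k$.

Apply Lemma 5 with $\varepsilon=b^{-6}/10$. A given $j$-box is then bad with probability at most $10^{-2^j}$. So for any two cells $v_0,v_1$,

$$\mathbb P(\text{every box containing }v_0\text{ or }v_1\text{ is good})\ge3/4. \tag{10}$$

**Lemma 6.** *Let $\delta=1/400b$. On the event in (10) there is a random self-avoiding route $\Gamma$ of face-adjacent good cells from $v_0$ to $v_1$, such that two independent copies satisfy $\mathbb E\,e^{\delta|\Gamma\cap\Gamma'|}\le2$.*

*Proof.* Start from the single top box. We refine a route $\Gamma_j$ of good $j$-boxes into a route $\Gamma_{j-1}$ as follows.

On each face crossed, choose a uniform pair of adjacent good sub-boxes, one on each side. There are at least $b^2-2$ choices. This fixes an entry and an exit in each box. In the terminal boxes, the sub-boxes containing $v_0$ and $v_1$ serve as first entry and last exit.

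In each box choose a uniform sub-box. Join the entry and the exit to it by changing one coordinate at a time, starting with the coordinate normal to the face crossed, if there is one. Bypass the bad sub-box, if any, through the sub-boxes that touch it. Then erase loops. All choices are independent.

The piece in a box lies within distance one of six lines, so it has at most $54b$ sub-boxes. In a nonterminal box, the two fixed coordinates of each line take any given value with probability at most $2/b^2$. A given sub-box is then used with probability at most $108/b^2$. Two independent pieces in that box thus have mean overlap at most $54\cdot108/b\le1/4$.

Pieces in boxes of the same checkerboard color are independent. Apply Cauchy–Schwarz to the two colors, and use $e^u\le1+2u$ on $[0,1]$. For $\delta'\le\delta$ this gives

$$\mathbb E\big(e^{\delta'|\Gamma_{j-1}\cap\Gamma'_{j-1}|}\,\big|\,\Gamma_j,\Gamma_j'\big)\le e^{108b\delta'}e^{(\delta'/2)|\Gamma_j\cap\Gamma_j'|},$$

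where the first factor accounts for the terminal boxes. Iteration gives the bound $e^{216b\delta+\delta}<2$. ∎

## III. Results

Let $W$ be the expected number of visits of simple random walk to its starting point, that is, Watson's integral. Let $\Sigma=\frac12\sum_{e\in\mathcal S}ee^{\mathsf T}$, and define

$$A=\frac{8z\,\zeta(3/2)}{(2W-1)(8\pi)^{3/2}\sqrt{\det\Sigma}} . \tag{11}$$

| lattice | $H_s/J$ | $W$ | $\det\Sigma$ | $A$ |
|---|---|---|---|---|
| sc | 12 | 1.5164 | 1 | 0.490 |
| bcc | 16 | 1.3932 | 4 | 0.371 |

**Theorem 1 (canted phase).** *On both lattices there are constants $A',\mu_0,c,C>0$ with the following property. If $H<H_s$, $T\ge0$ and*

$$A'(k_BT/J)^{3/2}\le(H_s-H)/J\le\mu_0,$$

*then for all even $L\ge L_0(H/J)$,*

$$c\,(H_s-H)/J\le m_\perp^2\le C\,(H_s-H)/J .$$

*At $T=0$ the state is the zero-temperature limit at fixed $L$.*

**Theorem 2 (paramagnetic phase).** *Let $\varepsilon>0$, and let $T>0$ be small enough, depending on $\varepsilon$. If*

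$$(H_s-H)/J\le(A-\varepsilon)(k_BT/J)^{3/2},$$

*then $\sum_x|\langle\sigma_0^1\sigma_x^1\rangle|$ is bounded uniformly in $L$, and both $m_\perp$ and $m_\parallel$ tend to zero. The same holds at every $T>0$ if $H>H_s$.*

Define $H_c(T)$ as the supremum of the fields at which $m_\perp$ does not tend to zero. Together the theorems give, for small $T$,

$$\boxed{\ (A-o(1))\Big(\frac{k_BT}J\Big)^{3/2}\le\frac{H_s-H_c(T)}J\le A'\Big(\frac{k_BT}J\Big)^{3/2}.\ } \tag{12}$$

### Proof of Theorem 1

Number conservation gives

$$L^6m_\perp^2=2\sum_{x,y}\langle a_x^\dagger a_y\rangle+\sum_x(1-2\rho_x). \tag{13}$$

The upper bound follows from Lemma 2 and $\langle a_x^\dagger a_y\rangle\le\sqrt{\rho_x\rho_y}$.

For the lower bound, let $\operatorname{bin}(k)=2^{-M}\binom Mk$. Fix $M$ so large that

$$\mathcal N:=\sum_k\min\{\operatorname{bin}(k),\operatorname{bin}(k+1)\}=1-\max_k\operatorname{bin}(k)\ge e^{-\delta}.$$

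Then fix $R$ as required for (10). From now on $R$ and $K$ are constants.

*Moving one magnon between distant cells.* Fix $v_0\ne v_1$ and condition on $\mathcal G$, on the event in (10). For a good cell $v$, let $k_v$ be the number of occupied ports. Let $p$ be the conditional law of the vector $\mathbf k=(k_v)$.

By (9), the numbers of carriers on a given side of each edge between good cells are independent, with law $\operatorname{bin}$. Given $\mathbf k$, the occupied ports form independent uniform subsets.

Put $\alpha(k)=\min\{\operatorname{bin}(k),\operatorname{bin}(k+1)\}/\mathcal N$. Both $\alpha(k)$ and $\alpha(k-1)$ are probability laws bounded by $e^\delta\operatorname{bin}(k)$.

Given a route $\Gamma$, give the number of carriers on the forward side of each of its edges the law $\alpha$. Let $f_\Gamma$ be the density of the new product law with respect to the old one. By independence, $\mathbb E(f_\Gamma f_{\Gamma'})\le e^{\delta|\Gamma\cap\Gamma'|}$. Averaging over the route of Lemma 6 therefore gives a law $p^-$ for $\mathbf k$ with $\sum(p^-)^2/p\le2$. Using $\alpha(k-1)$ instead gives a law $p^+$ with the same bound.

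Raising each forward count by one changes $\mathbf k$ only at the two ends of the route. So $p^+(\mathbf k')=p^-(\mathbf k)$, where $\mathbf k'=\mathbf k-1_{v_0}+1_{v_1}$. Two applications of Cauchy–Schwarz give

$$1\le\sum_{\mathbf k}\sqrt{p(\mathbf k)p(\mathbf k')}\ \sum_{\mathbf k}\frac{p^-(\mathbf k)p^+(\mathbf k')}{\sqrt{p(\mathbf k)p(\mathbf k')}}\le2\sum_{\mathbf k}\sqrt{p(\mathbf k)p(\mathbf k')}. \tag{14}$$

*Passing to the Gibbs state.* Let $\Psi(X,X')=Z^{-1/2}\langle X|e^{-\beta\mathsf H/2}|X'\rangle\ge0$. Then $\langle O\rangle=(\Psi,O\Psi)$ for operators acting on the first argument. Also, $\Psi^2$ is the joint law of the configurations $X_0$ and $X_{\beta/2}$ at times $0$ and $\beta/2$. Put

$$F_v(Y,X')=\sum_{x\in C_v}(a_x\Psi)(Y,X')^2=\sum_{x\in C_v\setminus Y}\mathbb P\big(X_0=Y\cup\{x\},\,X_{\beta/2}=X'\big).$$

Let $F_v^{\mathcal G}(Y)=\sum_{x\in C_v\setminus Y}\mathbb P(X_0=Y\cup\{x\}\mid\mathcal G)$. In a good cell the ports are distinct sites, and none is occupied by a non-carrier. Suppose $Y$ consists of the magnons fixed by $\mathcal G$, together with $y_v$ ports in each good cell $v$. Summing over the vacant ports of $v_i$ gives

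$$F_{v_i}^{\mathcal G}(Y)\ge p(\mathbf y+1_{v_i})\Big/\prod_v\binom{d_v}{y_v},\qquad i=0,1 .$$

Hence (14) gives $\sum_Y(F_{v_0}^{\mathcal G}F_{v_1}^{\mathcal G})^{1/2}\ge1/2$. The configuration $X_{\beta/2}$ is $\mathcal G$-measurable, so Cauchy–Schwarz and (10) give

$$\sum_{Y,X'}\sqrt{F_{v_0}F_{v_1}}\ge3/8. \tag{15}$$

*Coherence inside a cell.* Let $\bar a_v=\ell^{-3/2}a(1_{C_v})$. Then $F_v=(\bar a_v\Psi)^2+\mathcal R_v$, where

$$\mathcal R_v=\frac1{2\ell^3}\sum_{x,x'\in C_v}(a_x\Psi-a_{x'}\Psi)^2 .$$

Translation invariance and the triangle inequality give $\sum\mathcal R_v\le C\ell^5\langle\mathsf H_0\rangle/L^3$. The Gibbs variational principle for $\mathsf H_0/2$, together with $Z\ge1$, gives

$$\tfrac12\langle\mathsf H_0\rangle\le\mu\sum_x\rho_x+\beta^{-1}\log\operatorname{Tr}e^{-\beta\mathsf H_0/2}.$$

Remove the hard core, keeping at most $L^3$ bosons in the zero mode. The logarithm is then at most $\log(L^3+1)+CL^3\beta^{-3/2}$. For large $L$ we obtain

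$$\sum\mathcal R_v\le C\ell^5(\mu^2+\beta^{-5/2})\le C\{\ell^{-1}+(t/\beta)^{5/2}\}.$$

Moreover $\sum F_v=\langle N_v\rangle\le CK$ and $0\le\sqrt{F_v}-\bar a_v\Psi\le\sqrt{\mathcal R_v}$. So (15) yields

$$\langle\bar a_{v_0}^\dagger\bar a_{v_1}\rangle\ge\tfrac38-C\{\ell^{-1}+(t/\beta)^{5/2}\}^{1/2}.$$

The right side is at least $1/4$ when $\mu$ and $t/\beta$ are below suitable constants. Since $t\asymp\mu^{-2/3}$, these are the hypotheses of the theorem, for suitable $\mu_0$ and $A'$.

All terms of (13) are nonnegative, and $\ell b^n>L/2b$. Summing over pairs of cells gives $m_\perp^2\ge c\ell^{-3}\ge c\mu$. No threshold for $L$ depended on $\beta$, so the case $T=0$ follows as well. ∎

### Proof of Theorem 2

Take $V=0$ and let $\chi=\sum_x\int_0^\beta G(x,y;s)\,ds$. By (3),

$$\sum_x\langle a_y^\dagger a_x\rangle\le e^{\beta\max(\mu,0)}\chi/\beta .$$

Lemma 1(b) and translation invariance give $m_\parallel\le m_\perp$. It therefore suffices to bound $\chi$ for $L\ge\beta$.

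Decompose the permutations in the path formula into cycles [11]. Then $\chi$ is the mass of a positive measure $\mathfrak M$ on configurations of closed loops together with one open path from $y$, of arbitrary duration. All paths are wound on the time circle, and each pair of strands has the factor $w$. Call the endpoint of the open path its *head*.

For $e\in\mathcal S$, let $E_e$ be the event that the site $\text{head}+e$ is occupied at the time of the head. Summing and integrating (3) gives

$$4\sum_{e\in\mathcal S}\mathfrak M(E_e)-\mu\chi=1-2\rho_y\le1. \tag{16}$$

For $\mu<0$ this gives $\chi\le1/|\mu|$, which settles the case $H>H_s$.

Now let $\beta\to\infty$, with $\mu\le2^{3/2}(A-\varepsilon)\beta^{-3/2}$. We may assume $\chi\ge\beta^{3/2}$. We shall prove that, uniformly under these conditions,

$$\liminf\ \beta^{3/2}\,\frac{\mathfrak M(E_e)}\chi\ge\frac{2\zeta(3/2)}{(2W-1)(4\pi)^{3/2}\sqrt{\det\Sigma}} . \tag{17}$$

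Then (16) and (11) give $\chi\le C\beta^{3/2}/\varepsilon$, as required.

*Extending the open path.* Fix an integer $m$. An open path longer than $\tau=(m+2)\beta$ is obtained from an *old* configuration by attaching a free walk $\gamma$ of duration $\tau$ to its head. The new weight is $e^{\mu\tau}\mathcal W_{\rm ext}\mathcal W_{\rm int}$. Here $\mathcal W_{\rm ext}$ contains the interactions with old strands, and $\mathcal W_{\rm int}$ those among new strands.

Open paths shorter than $\tau$ have total mass $O(\beta)=o(\chi)$. Under the product of $\mathfrak M/\chi$ and the law of $\gamma$, we therefore have $e^{\mu\tau}\,\mathbb E(\mathcal W_{\rm ext}\mathcal W_{\rm int})\to1$. Both weights are at most one, and $\mu\tau\le o(1)$. Hence

$$\mu\beta\to0,\qquad\mathbb E\,\mathcal W_{\rm ext}\to1. \tag{18}$$

For each $k\le m$ we keep two ways in which $E_e$ can occur:

- The walk $\gamma$ was at $\text{head}+e$ exactly $k$ periods before its end. This has free mass $p_{k\beta}(0,e)$.
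- An additional closed loop of duration $k\beta$ passes through $\text{head}+e$. This has free mass $p_{k\beta}(0,0)$.

These $2m$ contributions are disjoint, by the hard core. Each mass equals $(1+o(1))(4\pi k\beta)^{-3/2}/\sqrt{\det\Sigma}$. Normalize each contribution to a probability law for the new strands. We show that under each of these laws $\mathbb E\,\mathcal W_{\rm ext}\to1$ and $\liminf\mathbb E\,\mathcal W_{\rm int}\ge1/(2W-1)$. Letting $m\to\infty$ then gives (17).

*Interaction with old strands.* The first two periods of $\gamma$ keep their free law, so (18) applies to them. Cut all other new strands into quarter-periods. Each piece has law at most $C_m\beta^{-3/2}\nu$, and its distance from the old head is tight on the scale $\sqrt\beta$.

Compare such a piece with the piece of a free $\gamma$ that covers the same part of the time circle during the second period. On paths starting within $\varrho\sqrt\beta$ of the old head, the latter has law at least $c_\varrho\beta^{-3/2}\nu$. By (18), the external weight of every piece therefore tends to one in probability. The number of pieces is bounded, so $\mathbb E\,\mathcal W_{\rm ext}\to1$.

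*Interaction among new strands.* Measure time $u$ backward from the end. Call the two strands that end at the head and at $\text{head}+e$ the *main pair*. At time $u$ they are within distance two with probability at most $C_m(1+\min(u,\beta))^{-3/2}$. For any other pair of new strands this probability is at most $C_m\beta^{-3/2}$. Both bounds follow from independence of increments and $p_s\le C(1+s)^{-3/2}$.

A contact in a time interval is either present at its start or created by a jump. Inserting a jump only shifts increments by one step, so the same bounds control the rate at which contacts are created. Fix $u_0\ge1$. Contacts other than those of the main pair during $[0,u_0]$ then have probability at most $C_m(u_0^{-1/2}+\beta^{-1/2})$.

By the local central limit theorem, the relative position of the main pair on $[0,u_0]$ converges to a walk with generator $2\Delta$ started at $e$. Let $\phi(x)$ be the probability that this walk, started at $x\in\mathbb Z^3$, survives forever when it is killed on reaching $0$ and at rate $2$ on $\mathcal S$. Letting $u_0\to\infty$ gives $\liminf\mathbb E\,\mathcal W_{\rm int}\ge\phi(e)$.

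The function $\phi$ is the unique solution of

$$\Delta\phi=1_{\mathcal S}\,\phi\ \text{ off the origin},\qquad\phi(0)=0,\qquad\phi(\infty)=1 .$$

Let $g$ be the Green function of simple random walk, so that $g(0)=W$ and $g(e)=W-1$. Off the origin, $\phi=1-\lambda g$ solves the problem provided that $-(1-\lambda W)=1-\lambda(W-1)$. Thus $\lambda=2/(2W-1)$ and $\phi(e)=1/(2W-1)$. This proves (17). ∎

## IV. Conclusions

We have proved that the isotropic spin-1/2 antiferromagnet on the sc and bcc lattices has a canted phase below saturation, with $m_\perp\asymp(H_s-H)^{1/2}$ in the region of Theorem 1. Its frontier obeys the two-sided $T^{3/2}$ law (12).

This confirms the low-temperature part of the conjecture of [5]. The frontier ends at $H_s=2zJ$ and reaches the field axis perpendicularly, since $(H_s-H_c(T))/T\to0$. It never rises above its zero-temperature value. At a fixed field close to $H_s$, order persists from $T\asymp(H_s-H)^{2/3}$ all the way down to $T=0$.

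The ordered phase also differs from the one assumed in the cluster schemes. By Lemma 1(b), $m_\parallel\le m_\perp$ at every field and temperature. So the isotropic model has no phase that is ordered only along the field.

Three questions remain open. The amplitude $A$ equals the Hartree–Fock value computed with the exact two-magnon scattering amplitude, as in the theory of [3]. We expect it to be exact, but our $A'$ is larger and is not computed. We have not excluded further transitions between the two curves in (12). Finally, Theorem 1 does not cover intermediate fields.
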